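\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[parfill]{parskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Ext}{\operatorname{Ext}}

\begin{document}
\title[Generic singularities and BGG complexes]
{Generic singularities of simply-laced Schubert varieties and homology of BGG complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the generic singularities of Schubert varieties for all semi-simple
groups of simply-laced type. Along every irreducible component of the singular
locus, the transversal slice is the cone over a minuscule flag variety. The cones
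which occur are indexed by simply-laced Dynkin diagrams with one marked node.
The argument is uniform and its only computational input is type $A_3$.

As an application, we find the highest composition factors of the homology of
all regular BGG complexes in types $A$, $D$ and $E$, together with their
multiplicities and homological positions.
\end{abstract}

\maketitle

\section{Introduction and description of the results}\label{s1}

Bernstein, Gelfand and Gelfand resolved every simple finite dimensional module over
a semi-simple complex Lie algebra by direct sums of Verma modules, see \cite{BGG}.
Their recipe attaches a complex to each simple module in the principal block of
category $\mathcal{O}$, and Mazorchuk and Mr{\dj}en extended it to singular blocks
in \cite{MM}. In general these complexes are not exact. In the principal block,
exactness amounts to rational smoothness of a Schubert variety, see \cite{BH}, and
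\cite{Dh} for the link with constant sheaves. To understand \emph{how} exactness
fails, one needs to know how a Schubert variety looks along the irreducible
components of its singular locus.

These \emph{generic singularities} were determined by Brion and Polo in \cite{BP}
for a class of Schubert varieties which includes those in minuscule and cominuscule
flag varieties. In type $A$, the components of the singular locus were found in
\cite{BW,Co,KLR,Ma1}, and Cortez \cite{Co} and Manivel \cite{Ma2} showed that
every generic singularity is a quadric cone or a cone of matrices of rank at most one.
These proofs depend on the combinatorics of permutations. In other types one has the
results of Peterson and of Carrell and Kuttler \cite{CK}, which locate the singular
points, and the bound of Gaetz and Gao \cite{GG} on the lowest non-constant term of a
Kazhdan-Lusztig polynomial. To our knowledge, the generic singularities in the
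full flag varieties of types $D$ and $E$ had not been classified.

In this paper we classify generic singularities in all simply-laced types.
Theorem~\ref{thm:main} says that each of them is the cone over a minuscule flag
variety, and that the cones which occur are exactly the singular ones among the cones
of lines through a point of a variety $G/P$, with $G$ simply-laced and $P$ maximal.
The cone can be read off from a small graph, defined in terms of the Bruhat order.
This gives the Kazhdan-Lusztig polynomial, the multiplicity and the dimension of the
tangent space at every generic singular point. It also determines the highest
composition factors of the homology of BGG complexes, see Theorem~\ref{thm:bgg}.
We do not treat types $B$, $C$, $F$ and $G$. Our result describes the singularity along a
given component, and does not list the components by patterns as is done in type $A$.

The proof starts by passing to fixed points of subtori, a method used in
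\cite{Br,BiBr,CK}. Fixed loci of rank three force the torus-stable curves through a
generic singular point to obey a parallelogram law. We deduce from this law that the
curves are arranged like the weights of a minuscule representation. This step is close
in spirit to Maurer's work on basis graphs of matroids \cite{Mau}, to the root graphs of
\cite[Chapter~3]{BCN}, and to M\"unch's reflective graphs \cite{Mu}, although we use
no results from these sources. Finally, we recover the singularity from its graph.

Section~\ref{s2} fixes notation and states the main theorem. The graph is introduced
in Section~\ref{s3} and classified in Section~\ref{s4}. In Section~\ref{s5} we identify the
singularity. Section~\ref{s6} completes the proof and specializes the answer to
types $A$ and $D$. Section~\ref{s7} is devoted to BGG complexes.

\section{Setup}\label{s2}

\subsection{Slices}\label{s2.1}

Let $G$ be a connected semi-simple complex group of simply-laced type, with opposite
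Borel subgroups $B$ and $B^-$, maximal torus $T=B\cap B^-$ and Weyl group $W$. Let
$\Phi\supset\Phi^+$ be the roots and the positive roots. They span a Euclidean space
$V$, normalized so that $(\alpha,\alpha)=2$ for $\alpha\in\Phi$. We identify $W$ with the
set of $T$-fixed points of $G/B$, and write $X_w=\overline{BwB/B}$.

For $x\in W$, put $\Phi_x=\{\alpha\in\Phi^+\colon s_\alpha x>x\}$. The cell $B^-xB/B$ is an
affine space with coordinates $p_\alpha$, $\alpha\in\Phi_x$, where $p_\alpha$ is a
$T$-eigenfunction of weight $\alpha$. Denote the coordinate axes by $C_\alpha$.
For $x\leq w$, put
\begin{displaymath}
N=N_{x,w}=X_w\cap B^-xB/B,\qquad
A=\{\alpha\in\Phi_x\colon s_\alpha x\leq w\},\qquad d=l(w)-l(x).
\end{displaymath}
We write $N^\circ=N\setminus\{x\}$ and $C_\alpha^\circ=C_\alpha\setminus\{x\}$.
The following facts are standard, see \cite{KL,Ca,BL}.
\begin{itemize}
\item The \emph{slice} $N$ is an irreducible normal affine variety of dimension $d$,
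and $x$ has a neighborhood in $X_w$ isomorphic to $\C^{l(x)}\times N$.
\item The irreducible $T$-stable curves in $N$ are the $C_\alpha$ with $\alpha\in A$.
Every closed $T$-stable subvariety of $N$ of positive dimension contains one of them.
\end{itemize}
We call $x$ a \emph{generic singular point} of $X_w$ if $X_x$ is an irreducible component of the
singular locus of $X_w$. Equivalently, $x$ is the unique singular point of $N$.
A Schubert variety in $G/P$ has the same generic singularities as its preimage in
$G/B$, so it is enough to consider $G/B$.

\subsection{Marked diagrams and their cones}\label{s2.2}

A \emph{marked diagram} $(D,i)$ is a connected simply-laced Dynkin diagram $D$ with a chosen node $i$.
Grade the corresponding simple Lie algebra by the coefficient of the $i$-th simple root.
The component of degree one is a minuscule module over the component of degree zero.
Let $C(D,i)$ be the cone of highest weight vectors in this module (including $0$), and let $Z(D,i)$ be its
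projectivization. The cone $C(D,i)$ is normal. It is a vector space if $i$ is an
end node in type $A$, and otherwise it has an isolated singularity.
The varieties $Z(D,i)$ are the following.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|}
\hline
$D$ & $Z(D,i)$\\ \hline
$A_n$ & $\PP^a\times\PP^b$, where $a+b=n-1$\\ \hline
$D_n$ & $\Gr(2,n)$; \ $\PP^a\times Q^{2m}$, where $m\geq 1$ and $a+m=n-2$\\ \hline
$E_n$ & $\mathbb{S}_{n-1}$; \ $\Gr(3,n)$; \ $\PP^1\times\Gr(2,n-1)$; \ $\PP^1\times\PP^2\times\PP^{n-4}$;\\
 & $\PP^{n-5}\times\Gr(2,5)$; \ $\PP^{n-6}\times\mathbb{S}_5$; \
 $\PP^{n-7}\times E_6/P_1$ $(n\geq 7)$; \ $E_7/P_7$ $(n=8)$\\ \hline
\end{tabular}
\end{center}

Here $Q^{2m}$ is the smooth quadric of dimension $2m$, and $\mathbb{S}_k$ is the spinor variety of type $D_k$.

The \emph{graph} of a minuscule representation of a simply-laced Lie algebra has the weights as
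vertices, two of them being adjacent if they differ by a root. We write $\Gamma(D,i)$ for the graph of the
module above. In such a graph, the squared Euclidean distance between two weights is twice
their distance in the graph. Hence the graph determines the cone of highest weight vectors.

Every minuscule graph is a Cartesian product of graphs of the following kinds:
\begin{itemize}
\item Johnson graphs $J(n,k)$, for Grassmannians (complete graphs are the case $k=1$);
\item \emph{cocktail party graphs}, for quadrics; in these, each vertex $\alpha$ is adjacent to all other
vertices except one, denoted $\alpha'$;
\item halved cubes, for spinor varieties;
\item the Schl\"afli graph, for $E_6/P_1$, and the Gosset graph, for $E_7/P_7$.
\end{itemize}

\subsection{The main result}\label{s2.3}

\begin{theorem}\label{thm:main}
Let $G$ be of simply-laced type.
\begin{enumerate}[$($a$)$]
\item\label{main.1} If $x$ is a generic singular point of $X_w$, then $N_{x,w}\cong C(D,i)$, for some
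marked diagram $(D,i)$.
\item\label{main.2} In this situation, $\Gamma(D,i)$ is isomorphic to the graph on $A$ in which $\alpha$ and
$\beta$ are adjacent if either $(\alpha,\beta)=1$, or $(\alpha,\beta)=0$ and $s_\alpha s_\beta x\leq w$.
Moreover, $l(s_\alpha x)=l(x)+1$, for all $\alpha\in A$.
\item\label{main.3} Every singular cone $C(D,i)$ is the slice at a generic singular point of a
Schubert variety for the group with Dynkin diagram $D$.
\end{enumerate}
\end{theorem}

Throughout Sections~\ref{s3}--\ref{s5}, we assume that $x$ is a generic singular point of $X_w$.

\section{The graph of a generic singularity}\label{s3}

\subsection{Pieces}\label{s3.1}

Let $E\subset V$ be a subspace spanned by roots. Denote by $T_E$ the identity component of
the common kernel of these roots, and by $G_E$ its centralizer in $G$. The fixed locus $N^E$ of $T_E$ in
$N$ is the zero set of the $p_\alpha$ with $\alpha\notin E$. We call the irreducible components of
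$N^E$ \emph{pieces} of \emph{rank} $\dim E$. For a piece $Y$, put $A_Y=\{\alpha\in A\colon C_\alpha\subset Y\}$.

The orbit $G_Ex$ is the flag variety of $G_E$. Its intersection with $X_w$ is closed and stable under
the Borel subgroup $B\cap G_E$, so it is a union of Schubert varieties. Thus every piece is a slice for $G_E$.
Furthermore, $N^E\setminus\{x\}$ is smooth, being the fixed locus of a torus in the smooth variety $N^\circ$.
Hence distinct components of $N^E$ meet only at $x$, and each of them is smooth away from $x$.

\begin{lemma}\label{lem:rank3}
For a piece $Y\subset N^E$ of rank at most three, one of the following holds.
\begin{enumerate}[$($a$)$]
\item\label{rank3.1} The functions $p_\alpha$, $\alpha\in A_Y$, identify $Y$ with an affine space.
\item\label{rank3.2} The root system $\Phi\cap E$ has type $A_3$, with simple roots $\beta_1,\beta_2,\beta_3$,
and $A_Y$ consists of four roots $(\alpha,\beta,\gamma,\delta)$ given by
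\begin{displaymath}
(\beta_1,\ \beta_1+\beta_2,\ \beta_2+\beta_3,\ \beta_3)\quad\text{or}\quad
(\beta_2,\ \beta_1+\beta_2,\ \beta_1+\beta_2+\beta_3,\ \beta_2+\beta_3).
\end{displaymath}
The piece $Y$ is a quadric cone $p_\alpha p_\gamma=c\,p_\beta p_\delta$, with $c\neq 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $Y$ is smooth at the attractive fixed point $x$, then it is equivariantly a vector space, and we
get \eqref{rank3.1}. Otherwise $x$ is a generic singular point of a Schubert variety for $G_E$.
In simply-laced types of rank at most three there are only two singular Schubert varieties, both in
type $A_3$, see \cite{BL}. They are $X_{s_2s_1s_3s_2}$, with singular locus $X_{s_2}$, and
$X_{s_1s_2s_3s_2s_1}$, with singular locus $X_{s_1s_3}$. Their slices are the two cones in \eqref{rank3.2}.
\end{proof}

\subsection{The graph}\label{s3.2}

Let $\Gamma$ be the graph on $A$ in which $\alpha\neq\beta$ are adjacent, written $\alpha\sim\beta$, if
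$C_\alpha$ and $C_\beta$ lie in a common piece of rank two. A \emph{square} is an induced cycle of
length four in $\Gamma$. We list its vertices in cyclic order.

\begin{lemma}\label{lem:basic}
The graph $\Gamma$ has the following properties.
\begin{enumerate}[$($a$)$]
\item\label{basic.1} For $\alpha\in A$, the functions $p_\alpha$ and $p_\beta$, $\beta\sim\alpha$, are local
coordinates on $N$ at each point of $C_\alpha^\circ$. In particular, each vertex has $d-1$ neighbors.
\item\label{basic.2} The graph $\Gamma$ is connected.
\item\label{basic.3} Let $\beta$ and $\delta$ be distinct non-adjacent neighbors of $\alpha$. Then
$\gamma=\beta+\delta-\alpha$ belongs to $A$, and $(\alpha,\beta,\gamma,\delta)$ is a square.
The numbers $(\alpha,\beta)$ and $(\alpha,\delta)$ belong to $\{0,1\}$ and are not both zero.
Moreover, $\beta-\alpha\perp\delta-\alpha$, that is,
\begin{equation}\label{eq:square}
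(\beta,\delta)=(\alpha,\beta)+(\alpha,\delta)-2.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q\in C^\circ_\alpha$. Decomposing under the identity component of $\ker\alpha$, we get
\begin{displaymath}
T_qN/T_qC_\alpha=\bigoplus_E T_qN^E/T_qC_\alpha,
\end{displaymath}
where $E$ runs over the planes which contain $\alpha$ and are spanned by roots. Near $q$, the variety $N^E$ is
a piece as in Lemma~\ref{lem:rank3}\eqref{rank3.1}, and each $p_\beta$ with $\beta\notin E$ vanishes on it.
This gives claim~\eqref{basic.1}.

The quotient of $N^\circ$ by a cocharacter which is positive on $\Phi^+$ is an irreducible projective
$T$-variety, whose fixed points correspond to $A$. Join two of them by an irreducible curve. By Borel's
fixed point theorem, this curve degenerates to a connected $T$-stable curve through the same two points.
Its components come from irreducible $T$-stable surfaces in $N$. The weights of the coordinates which are
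non-zero on such a surface span at most a plane, so the surface lies in a piece of rank two.
Claim~\eqref{basic.2} follows.

For claim~\eqref{basic.3}, let $E$ be the span of $\alpha,\beta,\delta$, and let $Y$ be the component of $N^E$
containing $C_\alpha$. If a piece of rank two lies in $N^E$ and meets $Y\setminus\{x\}$, then it lies in $Y$.
So $\beta,\delta\in A_Y$, and adjacency on $A_Y$ can be computed inside $Y$. In
Lemma~\ref{lem:rank3}\eqref{rank3.1}, any two elements of $A_Y$ are adjacent. Hence we are in the situation
of Lemma~\ref{lem:rank3}\eqref{rank3.2}. There $A_Y$ is a square, and the remaining assertions hold by inspection.
\end{proof}

\begin{lemma}\label{lem:recognition}
Let $f=(f_\alpha)\colon N\to\C^A$, where $f_\alpha$ is an eigenfunction of weight $\alpha$ which is
non-zero on $C_\alpha$. Assume that $f$ is an immersion along $C_\beta^\circ$, for some $\beta\in A$.
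Then $f(N)$ is closed, and $N\to f(N)$ is the normalization. This map is an isomorphism over a
neighborhood of $f(C_\beta^\circ)$.
\end{lemma}

\begin{proof}
The set $f^{-1}(0)$ is $T$-stable and contains no $C_\alpha$. So it equals $\{x\}$, and $f$ is finite.
Each $C_\alpha$ is mapped isomorphically onto the corresponding axis. The preimage of the $\beta$-axis is a
$T$-stable curve, hence equals $C_\beta$. Therefore the fiber over a non-zero point of this axis is one
reduced point, and $f$ is a closed embedding over a neighborhood of it. Thus $N\to f(N)$ is finite and
birational. It remains to recall that $N$ is normal.
\end{proof}

\begin{lemma}\label{lem:edges}
The following holds.
\begin{enumerate}[$($a$)$]
\item\label{edges.1} The graph $\Gamma$ is not complete, and each of its edges lies in a square.
\item\label{edges.2} If $\alpha\sim\beta$, then $(\alpha,\beta)\in\{0,1\}$. Pieces of rank two have dimension at most two.
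\item\label{edges.3} For $\alpha\in A$, we have $l(s_\alpha x)=l(x)+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\Gamma$ were complete, then $|A|=d$, and Lemma~\ref{lem:recognition} with $f_\alpha=p_\alpha$ would give
$N\cong\C^d$. But $N$ is singular.

Suppose that an edge $\alpha\sim\beta$ lies in no square. By Lemma~\ref{lem:basic}\eqref{basic.3}, the
vertices $\alpha$ and $\beta$ have the same neighbors outside $\{\alpha,\beta\}$. Since $\Gamma$ is
regular, connected and not complete, there is a vertex $\gamma$ at distance two from $\alpha$, and hence from $\beta$.
The common neighbors of $\alpha$ and $\gamma$ are also the common neighbors of $\beta$ and $\gamma$.
They form a non-empty finite set, stable under both $\xi\mapsto\alpha+\gamma-\xi$ and
$\xi\mapsto\beta+\gamma-\xi$. This set is then stable under translation by $\beta-\alpha$, which is absurd.
This proves claim~\eqref{edges.1}.

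The first part of claim~\eqref{edges.2} now follows from Lemma~\ref{lem:basic}\eqref{basic.3}.
A piece of rank two and dimension three would contain both simple roots of a subsystem of type $A_2$.
These would be adjacent with product $-1$, which we have just excluded.

Finally, $l(s_\alpha x)-l(x)=|\Phi_x|-|\Phi_{s_\alpha x}|$. Count the right hand side plane by plane.
The root $\alpha$ contributes $1$. The other roots in a plane $E\ni\alpha$ contribute $0$ in total, unless
$\Phi\cap E$ has type $A_2$ and $x$, $s_\alpha x$ are the lowest and the highest fixed points of $G_Ex$.
In the latter case $G_Ex\subset X_w$, which gives a piece of rank two and dimension three.
Claim~\eqref{edges.3} follows.
\end{proof}

We call an edge $\alpha\sim\beta$ \emph{short} if $(\alpha,\beta)=1$ and \emph{long} if $(\alpha,\beta)=0$.
The vector $\beta-\alpha$ has squared length $2$ or $4$, respectively. In the first case it is a root.

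\subsection{Cells}\label{s3.3}

We view a rational linear function on $V$ as a cocharacter of $T$, after scaling. We say that $p$
\emph{flows} to $q$ under $\kappa$ if $\lim_{t\to0}\kappa(t)^{-1}p=q$. Along such a flow, eigenfunctions of
positive $\kappa$-weight tend to zero.

Let $\psi$ and $\varphi$ be rational linear functions. Assume that $\psi$ is positive on $A$ and that the ratios
$r(\alpha)=\varphi(\alpha)/\psi(\alpha)$, $\alpha\in A$, are pairwise different. Put
$\kappa_\alpha=\varphi-r(\alpha)\psi$. Let $S_\alpha$ be the set of points of $N^\circ$ which flow to a point
of $C_\alpha^\circ$ under $\kappa_\alpha$. A neighbor $\beta$ of $\alpha$ is called \emph{lower} if
$r(\beta)<r(\alpha)$, and \emph{higher} otherwise.

\begin{lemma}\label{lem:cells}
The variety $N^\circ$ is the disjoint union of the locally closed subsets $S_\alpha$. Moreover:
\begin{enumerate}[$($a$)$]
\item\label{cells.1} If $r(\beta)<r(\alpha)$, then $p_\beta$ vanishes on $S_\alpha$. In particular,
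$\overline{S_\alpha}$ does not meet $C^\circ_\beta$.
\item\label{cells.2} Near $C_\alpha^\circ$, the set $S_\alpha$ is defined by the equations $p_\beta=0$, where
$\beta$ runs over the lower neighbors of $\alpha$.
\item\label{cells.3} The function $p_\alpha$ and the functions $p_\beta$, for the higher neighbors $\beta$ of $\alpha$,
identify $S_\alpha$ with the product of $\C^*$ and an affine space.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $\C[N]$ is a domain which is finite over the subring generated by the $p_\alpha$, $\alpha\in A$.
Hence $\psi$ is positive on all its non-zero weights, and $N^\circ/\psi$ is projective. By
Lemma~\ref{lem:basic}\eqref{basic.1}, the fixed points of $\varphi$ on this quotient are the images of the
$C_\alpha^\circ$. Taking limits under $\varphi$ gives the decomposition.
Claim~\eqref{cells.1} holds since $\kappa_\alpha(\beta)<0$.

Now apply the theorem of Bia{\l}ynicki-Birula \cite{BB} to the action of $\kappa_\alpha$ on the smooth variety $N^\circ$.
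It says that $S_\alpha$ is locally closed and is an affine bundle over $C^\circ_\alpha$, and that
its conormal space along $C_\alpha^\circ$ is the part of negative weight of the cotangent space.
Together with Lemma~\ref{lem:basic}\eqref{basic.1}, this gives claims~\eqref{cells.2} and~\eqref{cells.3}.
\end{proof}

\section{Combinatorics of the graph}\label{s4}

\subsection{Geodesics and squares}\label{s4.1}

We write $\dist$ for the distance in $\Gamma$. The \emph{steps} of a path are the differences of its consecutive vertices.

\begin{lemma}\label{lem:geodesic}
The steps of a geodesic are pairwise orthogonal, and any permutation of them yields a geodesic with the same ends.
Consequently,
\begin{displaymath}
(\alpha,\beta)=2-\dist(\alpha,\beta)-c(\alpha,\beta),
\end{displaymath}
where $c(\alpha,\beta)\geq0$ is the number of long edges on any geodesic from $\alpha$ to $\beta$.
In particular, $(\alpha,\beta)=1$ implies $\alpha\sim\beta$.
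\end{lemma}

\begin{proof}
By Lemma~\ref{lem:basic}\eqref{basic.3}, two consecutive steps of a geodesic are orthogonal and can be swapped.
The formula follows by computing $|\alpha-\beta|^2$.
\end{proof}

\begin{lemma}\label{lem:squares}
Let $(\alpha,\beta,\gamma,\delta)$ be a square.
\begin{enumerate}[$($a$)$]
\item\label{squares.1} We have $\alpha+\gamma=\beta+\delta$.
\item\label{squares.2} If a vertex $\zeta$ outside the square is adjacent to two opposite vertices of the square,
then it is adjacent to all four.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_4$ be the steps around the square. Consecutive ones are orthogonal. So the vectors
$e_1+e_3$ and $e_2+e_4$ are orthogonal and have sum zero. Hence both vanish, which proves claim~\eqref{squares.1}.
If $\zeta$ is adjacent to $\alpha$ and $\gamma$ but not to $\beta$, then $(\alpha,\beta,\gamma,\zeta)$ is a square.
Then $\zeta=\delta$ by claim~\eqref{squares.1}. Claim~\eqref{squares.2} follows.
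\end{proof}

A \emph{claw} at $\alpha$ is a triple of pairwise non-adjacent neighbors of $\alpha$.

\begin{lemma}\label{lem:claw}
If $\Gamma$ has a long edge, then it has no claws, and its diameter is two.
\end{lemma}

\begin{proof}
Let $\alpha\sim\zeta$ be long, and suppose that $\beta_1,\beta_2,\beta_3$ is a claw at $\alpha$.
Put $\gamma=\beta_2+\beta_3-\alpha\in A$. If $\zeta$ is neither equal nor adjacent to either of $\beta_2,\beta_3$, then
Lemma~\ref{lem:basic}\eqref{basic.3} gives $(\zeta,\beta_2)=(\zeta,\beta_3)=-1$. Then $(\zeta,\gamma)=-2$, which
is impossible for positive roots. This shows, first, that no edge $\alpha\sim\beta_k$ is long, and, second, that
$\zeta$ is adjacent to at least two of the $\beta_k$, say to $\beta_2$ and $\beta_3$. By \eqref{eq:square}, applied at $\alpha$
and then at $\zeta$, we get $(\beta_2,\beta_3)=0$ and $(\zeta,\beta_2)=(\zeta,\beta_3)=1$. Hence $(\zeta,\gamma)=2$,
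that is, $\zeta=\gamma$. But $\gamma$ is not adjacent to $\alpha$. So there is no claw at $\alpha$.

Next we show that adjacent vertices $\alpha$ and $\beta$ have isomorphic graphs of neighbors. Put $e=\beta-\alpha$.
Define a map $\tau$ from the neighbors of $\alpha$ to those of $\beta$ as follows: $\tau(\beta)=\alpha$,
common neighbors are fixed, and $\tau(\gamma)=\gamma+e$ in the remaining cases. The same construction for $(\beta,\alpha)$
gives the inverse map, so it suffices to check that $\tau$ preserves adjacency.

This is clear unless one of the two vertices, say $\gamma$, is neither equal nor adjacent to $\beta$. In that case
$(\alpha,\beta,\gamma+e,\gamma)$ is a square. Let $\zeta$ be a neighbor of both $\alpha$ and $\gamma$. If $\zeta\sim\beta$,
then $\zeta\sim\gamma+e$ by Lemma~\ref{lem:squares}\eqref{squares.2}. If $\zeta\not\sim\beta$, then
$\zeta\not\sim\gamma+e$ by the same lemma, and so $\zeta+e\sim\gamma+e$ by Lemma~\ref{lem:basic}\eqref{basic.3}, applied at $\gamma$.
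In both cases $\tau(\zeta)\sim\tau(\gamma)$.

As $\Gamma$ is connected, it has no claws at all. A geodesic from $\alpha$ with steps $e_1,e_2,e_3$ would give
the claw $\alpha+e_1,\alpha+e_2,\alpha+e_3$, by Lemma~\ref{lem:geodesic}. Thus the diameter is two.
\end{proof}

\begin{corollary}\label{cor:affine}
For every square $(\alpha,\beta,\gamma,\delta)$ and every $\zeta\in A$, we have
\begin{displaymath}
\dist(\zeta,\alpha)+\dist(\zeta,\gamma)=\dist(\zeta,\beta)+\dist(\zeta,\delta).
\end{displaymath}
\end{corollary}

\begin{proof}
If there are no long edges, then $\dist(\zeta,\cdot)=2-(\zeta,\cdot)$, and we use Lemma~\ref{lem:squares}\eqref{squares.1}.
Otherwise Lemma~\ref{lem:claw} applies. The equality is clear if $\zeta$ belongs to the square. If it does not, then
it cannot be adjacent to exactly one vertex of the square, as this would produce a claw. By
Lemma~\ref{lem:squares}\eqref{squares.2}, it is adjacent to none of the vertices, to exactly the two ends of a side, or to all four.
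Since the diameter is two, the equality holds in each case.
\end{proof}

\subsection{A root system}\label{s4.2}

Let $\Lambda$ be the real vector space generated by symbols $\hat\alpha$, $\alpha\in A$, subject to the relations
$\hat\alpha+\hat\gamma=\hat\beta+\hat\delta$, for all squares $(\alpha,\beta,\gamma,\delta)$. There are linear maps
\begin{displaymath}
\pi\colon\Lambda\to V,\quad\pi(\hat\alpha)=\alpha,\qquad\text{and}\qquad
h\colon\Lambda\to\mathbb{R},\quad h(\hat\alpha)=1.
\end{displaymath}
By Corollary~\ref{cor:affine}, there is a symmetric bilinear form on $\Lambda$ such that
\begin{displaymath}
\langle\hat\alpha,\hat\beta\rangle=2-\dist(\alpha,\beta).
\end{displaymath}
The set $R=\{\hat\beta-\hat\alpha\colon\alpha\sim\beta\}$ spans $\Lambda_0=\ker h$.
Note that $\Lambda$ is spanned by any one vertex together with its neighbors, since each step of a geodesic
can be made the first one.

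\begin{proposition}\label{prop:graph}
We have $\Gamma\cong\Gamma(D,i)$, for some marked diagram $(D,i)$.
\end{proposition}

\begin{proof}
Let $e=\hat\beta-\hat\alpha\in R$. Then $\langle e,e\rangle=2$ and
\begin{displaymath}
\langle\hat\gamma,e\rangle=\dist(\gamma,\alpha)-\dist(\gamma,\beta)\in\{-1,0,1\},\qquad\gamma\in A.
\end{displaymath}
If this number is $-1$, then some geodesic starting at $\gamma$ has last step $e$. Making this step the first one, we see
that $\hat\gamma+e$ is a vertex. Similarly, if the number is $1$, then $\hat\gamma-e$ is a vertex. Hence the reflection
$r_e(v)=v-\langle v,e\rangle e$ permutes the vertices. It preserves the form, and so it is an automorphism of $\Gamma$.
Thus the $r_e$ generate a finite group $W_R$, which preserves $R$ and is transitive on the vertices.

Choose a $W_R$-invariant Euclidean product on $\Lambda_0$. For each $e\in R$, the function $\langle\cdot,e\rangle$ is a positive multiple of
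the Euclidean product with $e$. So our form is a positive multiple of the Euclidean product on each irreducible component.
It follows that the form is positive definite on $\Lambda_0$, and that $R$ is a simply-laced root system.

Write $\hat\alpha=z+\omega_\alpha$, with $\omega_\alpha\in\Lambda_0$ and $z\perp\Lambda_0$. The vector $z$ does not depend on $\alpha$.
The $\omega_\alpha$ form an orbit of minuscule weights, and have sum zero. By Lemma~\ref{lem:geodesic},
\begin{displaymath}
\langle\omega_\alpha-\omega_\beta,\omega_\alpha-\omega_\beta\rangle=2\dist(\alpha,\beta)\leq|\alpha-\beta|^2 .
\end{displaymath}
Averaging over $\alpha$ and $\beta$ gives $\langle\omega_\alpha,\omega_\alpha\rangle\leq2-|b|^2$, where $b\in V$ is the
barycenter of $A$. We have $b\neq0$, since $A\subset\Phi^+$. Therefore $\langle z,z\rangle>0$, and the form is positive
definite on $\Lambda$.

Choose simple roots for $R$, and let $\hat\alpha_0$ be the antidominant vertex. Together they form a basis of $\Lambda$
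consisting of vectors of squared length $2$, with mutual products in $\{0,-1\}$. So they define a Dynkin diagram $D$.
It is connected, since no element of $R$ is orthogonal to all vertices. Mark the node $i$ corresponding to $\hat\alpha_0$.
The orbit $W_R\hat\alpha_0$ is the set of roots of degree one, and two vertices are adjacent if and only if their product is $1$.
This proves the claim.
\end{proof}

\subsection{Three cases}\label{s4.3}

The map $\pi$ need not be injective, see Example~\ref{ex:D4}. This is the reason for the case distinction below.

\begin{proposition}\label{prop:cases}
At least one of the following holds.
\begin{enumerate}[$($a$)$]
\item\label{cases.1} The map $\pi$ is injective.
\item\label{cases.2} The graph $\Gamma$ is a cocktail party graph.
\item\label{cases.3} The graph $\Gamma$ is a product of two complete graphs.
\end{enumerate}
\end{proposition}

\begin{proof}
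Assume that \eqref{cases.2} and \eqref{cases.3} fail. We first show that no triangle in $\Gamma$ has exactly one long edge.

Suppose that there is such a triangle. By Lemma~\ref{lem:claw}, the minuscule graph $\Gamma$ has diameter two.
So it is $J(n,2)$ with $n\geq5$, the halved $5$-cube, or the Schl\"afli graph. In each of these, every triangle lies in
an induced copy of $J(5,2)$. This is clear for $J(n,2)$. In the other two graphs, every triangle has a common neighbor, and the
neighbors of a vertex form $J(5,2)$ and the halved $5$-cube, respectively.

Label the vertices of our copy of $J(5,2)$ as $\alpha_{ij}=\alpha_{ji}$. By Lemma~\ref{lem:squares}\eqref{squares.1}, the
vector $e_{ij}=\alpha_{ik}-\alpha_{jk}$ does not depend on $k$, and $e_{ij}+e_{jk}=e_{ik}$. For distinct $i,j,k,l$, the
vectors $e_{ij}$ and $e_{kl}$ are sides of a square. So they are orthogonal and are not both long. We may assume that
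$e_{12}$ and $e_{13}$ are short and $e_{23}$ is long, so that $e_{12}\perp e_{13}$. Then
\begin{displaymath}
(e_{14},e_{15})=(e_{12}+e_{24},\,e_{13}+e_{35})=0 .
\end{displaymath}
Hence $e_{45}$ is long, as is $e_{23}$. This is a contradiction.

Now let $\alpha\sim\beta$ be a short edge, and put $e=\hat\beta-\hat\alpha$. We claim that
\begin{equation}\label{eq:short}
(\pi(v),\pi(e))=\langle v,e\rangle,\qquad\text{for all }v\in\Lambda.
\end{equation}
It suffices to check this on $\alpha$ and its neighbors. On $\alpha$ and $\beta$, both sides are $-1$ and $1$, respectively.
On a common neighbor of $\alpha$ and $\beta$, both sides vanish, by what we have just proved. On any other neighbor of $\alpha$,
both sides are $-1$, by \eqref{eq:square}.

By \eqref{eq:short}, we have $\pi r_e=s_{\pi(e)}\pi$. Thus $s_{\beta-\alpha}$ preserves $A$. Short edges are precisely
the pairs in $A$ with product $1$. So their vectors form a root subsystem $R_1\subset\Phi$, whose Weyl group acts on $A$.
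Let $A_1,\dots,A_k$ be the orbits, and let $\alpha_j\in A_j$ be antidominant for $R_1\cap\Phi^+$. The two ends of a short edge lie in the same
orbit, so $(\alpha_j,\alpha_{j'})\leq0$ for $j\neq j'$.

Let $\Pi$ consist of $\alpha_1,\dots,\alpha_k$ and the simple roots of $R_1$. These are positive roots with pairwise non-positive
products, hence they are linearly independent. On the other hand, their lifts to $\Lambda$ span $\Lambda$, since every vertex is obtained from
some $\hat\alpha_j$ by applying lifts of simple reflections of $R_1$. Therefore $\pi$ is injective.
\end{proof}

\section{Identification of the slice}\label{s5}

We now prove that $N\cong C(D,i)$, where $(D,i)$ is given by Proposition~\ref{prop:graph}. By Subsection~\ref{s2.2}, it suffices to show
that $N$ is the cone of highest weight vectors in some minuscule representation with graph $\Gamma$.
We treat the three cases of Proposition~\ref{prop:cases} in turn.

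\subsection{The case when $\pi$ is injective}\label{s5.1}

Here $h$ and the functions $\dist(\alpha,\cdot)$ extend from $A$ to rational linear functions on $V$.
By Lemma~\ref{lem:basic}\eqref{basic.1}, the torus $T$ acts on $N$ through the quotient with character lattice
$\mathbb{Z}A$, and $h$ is a cocharacter of this quotient. At each point of $N^\circ$, some $p_\alpha$ with $\alpha\in A$ is
non-zero. Since $h(\alpha)=1$, the action of $h$ on $N^\circ$ is free. Hence $Z=N^\circ/h$ is a smooth projective variety with an ample line bundle
$\mathcal{L}$, and normality of $N$ gives
\begin{equation}\label{eq:cone}
\C[N]=\bigoplus_{k\geq0}H^0(Z,\mathcal{L}^k).
\end{equation}
The $T$-fixed points $z_\alpha$ of $Z$ are indexed by $A$. By Lemma~\ref{lem:edges}\eqref{edges.2}, the irreducible $T$-stable curves
of $Z$ correspond to the edges of $\Gamma$, and $\mathcal{L}$ has degree one on each of them.

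\begin{lemma}\label{lem:fields}
For each $\alpha\in A$, the global vector fields on $Z$ span $T_{z_\alpha}Z$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:cells} with $\psi=h$ and with a generic $\varphi$ such that
\begin{displaymath}
|\varphi(\gamma)-\dist(\alpha,\gamma)|<\tfrac1{10},\qquad\gamma\in A.
\end{displaymath}
By Lemma~\ref{lem:geodesic}, a vertex at distance $j$ from $\alpha$ has at least $j$ lower neighbors. So $S_\alpha$ is open.
Moreover, if $S_\gamma$ has codimension one, then $\alpha$ is the unique lower neighbor of $\gamma$.

Fix $\beta\sim\alpha$. In the coordinates on $S_\alpha$ given by Lemma~\ref{lem:cells}\eqref{cells.3}, consider the vector field
$\xi=p_\alpha\,\partial/\partial p_\beta$. It has weight $\alpha-\beta$. We claim that $\xi$ is regular on $N^\circ$.

Otherwise $\xi$ has a pole along some cell of codimension one. Choose such a cell $S_\gamma$ with $\varphi(\gamma)$ minimal, and let
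$k\geq1$ be the order of the pole. By Lemma~\ref{lem:cells}\eqref{cells.1}, the other polar divisors do not meet $C_\gamma^\circ$.
Being closed and $T$-stable, they do not meet $S_\gamma$. Since $p_\alpha$ is a local equation of $S_\gamma$ along $C^\circ_\gamma$, the field
$p_\alpha^k\xi$ is regular near $S_\gamma$ and is not identically zero on $S_\gamma$.

Let $\zeta$ be $\gamma$ or a neighbor of $\gamma$. The function $p_\alpha^k\,\xi(p_\zeta)$ has $\kappa_\gamma$-weight
\begin{displaymath}
\big(\varphi(\zeta)-\varphi(\gamma)\big)+k\big(\varphi(\alpha)-\varphi(\gamma)\big)+\big(\varphi(\alpha)-\varphi(\beta)\big)
<\tfrac65-\tfrac45k-\tfrac45<0 .
\end{displaymath}
So it vanishes on $S_\gamma$. As these $p_\zeta$ are local coordinates along $C_\gamma^\circ$, the field $p_\alpha^k\xi$ vanishes on $S_\gamma$.
This contradiction proves the claim.

The field $\xi$ is invariant under $h$, so it descends to $Z$. As $\beta$ varies, the resulting fields give a basis of $T_{z_\alpha}Z$.
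\end{proof}

Let $H$ be the identity component of the automorphism group of $Z$. By Lemma~\ref{lem:fields}, the $H$-orbit of each $z_\alpha$ is open.
A closed $H$-orbit contains some $z_\alpha$, by Borel's fixed point theorem. Hence $Z$ is homogeneous. It is also rational, by
Lemma~\ref{lem:cells}\eqref{cells.3}. By the theorem of Borel and Remmert \cite{BR}, the group $H$ is semi-simple and $Z$ is a flag variety of $H$.

Let $T_H$ be a maximal torus of $H$ containing the image of $T$. It permutes the finitely many $T$-fixed points and $T$-stable curves.
Being connected, it preserves each of them. Thus the two tori have the same fixed points and the same stable curves.
All these curves have degree one, so $\mathcal{L}$ corresponds to a minuscule weight. The group $H$ has no factors of type $B$ or $C$,
because the minuscule varieties of these types are homogeneous under larger groups, of types $D$ and $A$.
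So $H$ is simply-laced. By \eqref{eq:cone}, the slice $N$ is the cone of highest weight vectors in a minuscule representation with graph $\Gamma$.

\subsection{Cocktail party graphs}\label{s5.2}

Here $|A|=d+1$. Apply Lemma~\ref{lem:recognition} with $f_\alpha=p_\alpha$. We get that $N$ is the normalization of a
hypersurface $F=0$ in $\C^A$, where $F$ is an irreducible eigenpolynomial, and that this hypersurface is isomorphic to $N$ near each punctured axis.
By Lemma~\ref{lem:basic}\eqref{basic.1}, the derivative $\partial F/\partial p_{\alpha'}$ is non-zero on the $\alpha$-axis.
Hence $F$ contains a monomial $p_\alpha^{k(\alpha)}p_{\alpha'}$.

By Lemma~\ref{lem:squares}\eqref{squares.1}, the vector $\theta=\alpha+\alpha'$ does not depend on $\alpha$. The weight of $F$ is
$\theta+(k(\alpha)-1)\alpha$, for every $\alpha$. No two elements of $A$ are proportional, so $k(\alpha)=1$ for all $\alpha$, and $F$ has weight $\theta$.
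Since $|\theta-\alpha|=|\alpha|$, we have $(\theta,\alpha)=|\theta|^2/2>0$, for all $\alpha\in A$. Therefore $F$ is homogeneous of degree two.
It follows that $F$ is a linear combination of the products $p_\alpha p_{\alpha'}$, with all coefficients non-zero.
This is a non-degenerate quadric in at least four variables. It is normal, so it is isomorphic to $N$.

\subsection{Products of two complete graphs}\label{s5.3}

Write $A=\{\alpha_{ij}\colon0\leq i\leq a,\ 0\leq j\leq b\}$, where $a,b\geq 1$ and two vertices are adjacent if they share exactly one index.
Then $d=a+b+1$. By Lemma~\ref{lem:squares}\eqref{squares.1}, the vector $\alpha_{ij}-\alpha_{ij'}$ does not depend on $i$.
Any two edge vectors from different factors are sides of a square, so they are orthogonal and are not both long.
We may thus assume that all $\alpha_{ij}-\alpha_{ij'}$ are short. They form a root system of type $A_b$.
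The orthogonal projection $v_j$ of $\alpha_{ij}$ onto the span of this root system does not depend on $i$. The $v_j$ are the weights of the standard
representation, so
\begin{equation}\label{eq:signs}
(\alpha_{ij},v_j)>0\qquad\text{and}\qquad(\alpha_{ij'},v_j)<0,\quad\text{for }j'\neq j.
\end{equation}

\begin{lemma}\label{lem:divisor}
For each $j$, there is a $T$-stable prime divisor $D_j\subset N^\circ$ such that, for all $i$ and $j'$, the function $p_{ij}:=p_{\alpha_{ij}}$ is a
local equation of $D_j$ along $C_{\alpha_{ij'}}^\circ$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:cells} with $\varphi=-(\cdot,v_j)$ and a generic $\psi$. By \eqref{eq:signs}, the vertices with negative ratio are
the $\alpha_{ij}$, $0\leq i\leq a$. Let $\gamma$ be the vertex with the smallest positive ratio. It has exactly one lower neighbor, so the
closure $D_j$ of $S_\gamma$ is a divisor. All $p_{ij}$ vanish on $D_j$. Hence $D_j$ is disjoint from each $C^\circ_{\alpha_{ij}}$, along
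which $p_{ij}$ is a unit. This settles the case $j'=j$.

Suppose that $D_j$ contains $C^\circ_\alpha$, where $\alpha=\alpha_{ij'}$ and $j'\neq j$. Along this curve $p_{ij}$ is a local coordinate
vanishing on $D_j$, so it is a local equation of $D_j$. Let $\beta\neq\alpha_{ij}$ be a neighbor of $\alpha$. By \eqref{eq:signs}, the function
$p_{ij}$ vanishes on the piece with coordinates $p_\alpha,p_\beta$. So $D_j$ contains this piece, apart from $x$, and in particular it contains
$C_\beta^\circ$. The vertices $\alpha_{ij'}$ with $j'\neq j$ form a connected subgraph which contains $\gamma$. The claim follows.
\end{proof}

\begin{lemma}\label{lem:principal}
Let $\mathcal{D}$ be a $T$-stable divisor on $N^\circ$, and let $\chi$ be a weight. Assume that, along each $C_\alpha^\circ$, the divisor
$\mathcal{D}$ is the divisor of a rational eigenfunction of weight $\chi$. Then $\mathcal{D}=\operatorname{div}(y)$, for a rational eigenfunction $y$ of weight $\chi$.
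\end{lemma}

\begin{proof}
Fix any decomposition as in Lemma~\ref{lem:cells}, and let $S_\alpha$ be the open cell. It is factorial, so on it we have
$\mathcal{D}=\operatorname{div}(y)$, for a rational eigenfunction $y$. An eigenfunction which is a unit along $C^\circ_\alpha$ has weight in $\mathbb{Z}\alpha$.
So, after multiplying $y$ by a power of $p_\alpha$, we may assume that $y$ has weight $\chi$.

The divisor $\mathcal{D}-\operatorname{div}(y)$ is a combination of closures of cells of codimension one. Suppose that it is non-zero. Among the
cells which occur, choose $S_\gamma$ with minimal ratio, and let $\beta$ be the lower neighbor of $\gamma$. By Lemma~\ref{lem:cells}, along
$C^\circ_\gamma$ we have $\mathcal{D}-\operatorname{div}(y)=\operatorname{div}(p_\beta^m)$, with $m\neq0$. It is also the divisor of an eigenfunction of weight zero there.
Hence $m\beta\in\mathbb{Z}\gamma$, which is impossible.
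\end{proof}

Along $C^\circ_{\alpha_{ij'}}$, the divisor $D_j-D_0$ is the divisor of $p_{ij}/p_{i0}$. This function has weight $v_j-v_0$, which does not depend on $i$.
By Lemma~\ref{lem:principal}, we have $D_j-D_0=\operatorname{div}(y_j)$, for an eigenfunction $y_j$ of weight $v_j-v_0$. We take $y_0=1$. Put
\begin{displaymath}
f_{ij}=p_{i0}\,y_j .
\end{displaymath}
Since $p_{i0}$ vanishes on $D_0$, the function $f_{ij}$ is regular on $N^\circ$, and hence on $N$. It has weight $\alpha_{ij}$. Along each
$C^\circ_{\alpha_{ij'}}$, it equals $p_{ij}$ times a unit. In particular, $f_{ij}$ is non-zero on $C_{\alpha_{ij}}$, and the functions $f_{i0}$ and $f_{0j}$ are
local coordinates along $C^\circ_{\alpha_{00}}$. So Lemma~\ref{lem:recognition} applies to $f=(f_{ij})$.

The matrix $(f_{ij})$ has rank at most one. The variety of all such matrices is irreducible and normal, of dimension $a+b+1=d$.
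Therefore $f$ is an isomorphism from $N$ onto this variety, which is the cone over $\PP^a\times\PP^b$.

\section{The cones in each type}\label{s6}

\subsection{Proof of Theorem~\ref{thm:main}}\label{s6.1}

Claim~\eqref{main.1} was proved in Section~\ref{s5}. Let $\alpha,\beta\in A$ be distinct. If $(\alpha,\beta)=1$, then $\alpha\sim\beta$ by
Lemma~\ref{lem:geodesic}. If $(\alpha,\beta)=-1$, then $\alpha\not\sim\beta$ by Lemma~\ref{lem:edges}. If $(\alpha,\beta)=0$, then the plane spanned by
$\alpha$ and $\beta$ has type $A_1\times A_1$, so $\alpha\sim\beta$ if and only if $s_\alpha s_\beta x\leq w$.
Together with Proposition~\ref{prop:graph} and Lemma~\ref{lem:edges}\eqref{edges.3}, this gives claim~\eqref{main.2}.

Claim~\eqref{main.3} is in essence contained in \cite{BP}, and we recall the argument. Let $G$ have diagram $D$, let $P$ be the maximal parabolic
subgroup for the node $i$, and let $L$ be its Levi subgroup. The Schubert variety $X=\overline{Ps_iP/P}$ consists of one $P$-orbit and the base point.
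We have $X=P\cdot C$, where $C$ is the Schubert curve. As $C$ is $B$-stable, $X=L\cdot C$. Hence the intersection of $X$ with the opposite big cell is the
$L$-saturation of the root space of the $i$-th negative simple root. This is $C(D,i)$. It remains to pull $X$ back to $G/B$. \qed

\begin{example}\label{ex:D4}
In type $D_4$, consider the variety of isotropic planes in $\C^8$ which meet a fixed isotropic plane non-trivially. At the fixed plane, the slice is the
cone over $\PP^1\times\PP^3$, and $A$ consists of the eight roots $\varepsilon_i\pm\varepsilon_j$, with $i\in\{1,2\}$ and $j\in\{3,4\}$.
The marked diagram has type $A_5$, so it is not a subsystem of $\Phi$. Here $\dim\Lambda=5$ and $\dim V=4$, so $\pi$ is not injective.
\end{example}

\subsection{Local invariants}\label{s6.2}

\begin{corollary}\label{cor:KL}
Let $x$ be a generic singular point of $X_w$, with $N_{x,w}\cong C(D,i)$. Denote by $b_k$ the Betti numbers of $Z=Z(D,i)$.
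\begin{enumerate}[$($a$)$]
\item\label{KL.1} The multiplicity of $X_w$ at $x$ is $\deg Z$. The dimension of $T_xX_w$ is $l(x)$ plus the number of atoms of the Bruhat interval $[x,w]$.
\item\label{KL.2} The Kazhdan-Lusztig polynomial is
\begin{displaymath}
P_{x,w}(q)=\sum_{0\leq2j<d}(b_{2j}-b_{2j-2})\,q^j ,
\end{displaymath}
and it is different from $1$.
\end{enumerate}
\end{corollary}

\begin{proof}
The cone $C(D,i)$ spans a space of dimension $|A|$, which is the number of atoms by Theorem~\ref{thm:main}\eqref{main.2}. This gives claim~\eqref{KL.1}.
By \cite{KL2}, the polynomial $P_{x,w}$ records the local intersection cohomology of $N$ at $x$. For the cone over a smooth projective variety, this is the
primitive cohomology of the variety. If $P_{x,w}=1$, then Poincar\'e duality gives $b_{2j}=1$, for $0\leq j<d$. Then $|A|=d$ and $\Gamma$ is complete, contrary to
Lemma~\ref{lem:edges}.
\end{proof}

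In particular, we recover Peterson's theorem, see \cite{CK}, that the smooth and the rationally smooth loci of $X_w$ coincide in simply-laced types.

\subsection{Classical types}\label{s6.3}

The first part of the next statement is the theorem of Cortez and Manivel.

\begin{corollary}\label{cor:types}
In type $A$, every generic singularity is the cone over some $\PP^a\times\PP^b$ or $Q^{2m}$. In type $D$, every generic singularity is the cone over some
$\PP^a\times\PP^b$, $\PP^a\times Q^{2m}$ or $\Gr(2,n)$.
\end{corollary}

\begin{proof}
We may assume that $\Gamma$ is neither a cocktail party graph nor a product of two complete graphs. We use the notation from the proof of
Proposition~\ref{prop:cases}, and identify $\Lambda$ with its image. The set $\Pi$ is a base of a root subsystem of $\Phi$. If there are no long edges, then $\Pi$ has diagram $D$,
and the claim follows from the table in Subsection~\ref{s2.2}.

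Assume that there is a long edge. Then $\Gamma$ is $J(n,2)$ with $n\geq5$, the halved $5$-cube, or the Schl\"afli graph. By \eqref{eq:short}, the function
$c(\gamma,\cdot)$ is constant on each $A_j$. So edges inside an orbit are short, and there are at least two orbits.

The coefficient of $\alpha_j$ in the basis $\Pi$ is a linear function, equal to $1$ on $A_j$ and to $0$ on the rest of $A$. On $\Lambda_0$ it is a coweight of $R$.
Its dominant conjugate has value $1$ on the difference between the highest and the lowest vertex. In the three cases, this difference has coordinates
\begin{displaymath}
(1,2,\dots,2,1),\qquad(1,2,3,2,2),\qquad(2,2,3,4,3,2)
\end{displaymath}
in the simple roots of $R$, which has type $A_{n-1}$, $D_5$ and $E_6$, respectively. This excludes the Schl\"afli graph.

For the halved $5$-cube, each $A_j$ is the set on which one coordinate has a fixed sign. So there are two orbits, and they are the two half-spin orbits of
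$R_1=D_4$. Then $\Pi$ has type $E_6$, which is impossible in types $A$ and $D$.

For $J(n,2)$, each $A_j$ is the set of pairs containing a given index, or the complement of such a set. Again there are two orbits, and $R_1=A_{n-2}$.
The roots $\alpha_1$ and $\alpha_2$ are attached to the first and the second node of $A_{n-2}$. So $\Pi$ has a branch node, which is impossible in type $A$.
\end{proof}

\section{Homology of BGG complexes}\label{s7}

\subsection{The regular block}\label{s7.1}

Let $\mathfrak{g}$ be the Lie algebra of $G$, and let $w_0$ be the longest element of $W$. For $y\in W$, denote by $\Delta_y$, $\nabla_y$ and $L_y$ the Verma
module, the dual Verma module and the simple module with highest weight $yw_0\cdot0$. With this indexing, $\Delta_y\subset\Delta_z$ if and only if $y\leq z$.
The Kazhdan-Lusztig conjecture, in the form due to Vogan, see \cite[Section~8.11]{Hu}, says that
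\begin{equation}\label{eq:vogan}
P_{y,w}(q)=\sum_i\dim\Ext^i_{\mathcal{O}}(L_w,\nabla_y)\,q^{(l(w)-l(y)-i)/2}.
\end{equation}
The BGG complex $M_\bullet$ of $L_w$, see \cite{BH,MM}, has terms
\begin{displaymath}
M_i=\bigoplus_{\substack{y\leq w\\ l(y)=l(w)-i}}\Delta_y .
\end{displaymath}
Its differential is a signed sum of the inclusions attached to the covering relations. Let $K_\bullet$ be the kernel of the augmentation
$M_\bullet\to L_w$, and put $H_i(w)=H_i(K_\bullet)$. Thus $M_\bullet$ is a resolution of $L_w$ if and only if all $H_i(w)$ vanish.

\begin{theorem}\label{thm:bgg}
Let $\mathfrak{g}$ be simply-laced and $w\in W$.
\begin{enumerate}[$($a$)$]
\item\label{bgg.1} The maximal elements $x$ such that $L_x$ is a composition factor of $\bigoplus_iH_i(w)$ are precisely the generic singular points of $X_w$.
\item\label{bgg.2} Let $x$ be such a point, and let $d$ and $b_k$ be as in Corollary~\ref{cor:KL}. Then, for $i\geq0$, we have
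\begin{displaymath}
[H_i(w):L_x]=\begin{cases}b_{2j}-b_{2j-2},&\text{if }i=d-2j-1\text{ for an integer }j\geq1;\\ 0,&\text{otherwise}.\end{cases}
\end{displaymath}
\end{enumerate}
\end{theorem}

\begin{proof}
Let $y\leq w$, put $n=l(w)-l(y)$, and assume that no $L_z$ with $z>y$ occurs in the homology. We claim that $[H_i(w):L_y]$ is the coefficient of
$q^{(n-i-1)/2}$ in $P_{y,w}-1$.

By \eqref{eq:vogan} and our assumption, $\Ext^{>0}(H_i(w),\nabla_y)=0$ for all $i$. Therefore
\begin{displaymath}
\dim\Ext^i(K_\bullet,\nabla_y)=\dim\operatorname{Hom}(H_i(w),\nabla_y)=[H_i(w):L_y].
\end{displaymath}
Verma modules are homologically orthogonal to dual Verma modules. So $\Ext^i(M_\bullet,\nabla_y)$ is one-dimensional for $i=n$, and vanishes otherwise.

The module $L_y$ occurs in $M_n$ only once, as the top of $\Delta_y$. It survives under the differential if $n>0$, and under the augmentation if $n=0$.
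Hence $[H_n(w):L_y]=0$. In the long exact sequence
\begin{displaymath}
\ldots\to\Ext^i(L_w,\nabla_y)\to\Ext^i(M_\bullet,\nabla_y)\to\Ext^i(K_\bullet,\nabla_y)\to\Ext^{i+1}(L_w,\nabla_y)\to\ldots
\end{displaymath}
the first map is thus surjective for $i=n$. It is then bijective, since $P_{y,w}(0)=1$. Now the claim follows from \eqref{eq:vogan}.

The smooth points of $X_w$ form an upper set in $[e,w]$, and $P_{y,w}=1$ at each of them. By descending induction, the corresponding $L_y$ do not occur in the
homology. So the claim applies to every generic singular point, and Corollary~\ref{cor:KL}\eqref{KL.2} completes the proof.
\end{proof}

\begin{example}
For the cone over $\PP^1\times\PP^3$ in Example~\ref{ex:D4}, we have $d=5$ and $P_{x,w}=1+q$. So $L_x$ occurs in the homology exactly once, in position $2$.
For the cone over $E_7/P_7$, which appears in type $E_8$, we have $d=28$ and $P_{x,w}=1+q^5+q^9$. So $L_x$ occurs exactly twice, in positions $9$ and $17$.
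\end{example}

\subsection{Singular blocks}\label{s7.2}

Let $\lambda$ be a dominant integral weight, and let $\tilde{W}^\lambda$ be the set of longest representatives of the cosets of its dot-stabilizer in $W$.

\begin{corollary}
Let $x$ be a generic singular point of $X_w$, and assume that both $ww_0$ and $xw_0$ belong to $\tilde{W}^\lambda$. Then the multiplicity of $L(xw_0\cdot\lambda)$ in
the $i$-th homology of the augmented singular BGG complex of $L(ww_0\cdot\lambda)$ is given by Theorem~\ref{thm:bgg}\eqref{bgg.2}. In particular, this complex is not exact.
\end{corollary}

\begin{proof}
In \cite[Section~4]{MM}, the singular complex is obtained by translating $M_\bullet$ to the $\lambda$-wall and then cancelling isomorphisms between summands.
Cancellation does not change the homology. Translation is exact. It sends $L_y$ to $L(yw_0\cdot\lambda)$ if $yw_0\in\tilde{W}^\lambda$, and to zero otherwise.
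The claim follows.
\end{proof}

\end{document}
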